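\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\G}{{\mathbb{G}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\fS}{{\mathfrak{S}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\PGL}{PGL}
\renewcommand{\leq}{\leqslant}
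\renewcommand{\geq}{\geqslant}

\begin{document}
\title[Ennola duality and perverse equivalences]{Ennola duality and
perverse equivalences of unipotent blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1963, Ennola observed that the characters of $\GU_n(q)$ arise from those
of $\GL_n(q)$ by changing $q$ to $-q$. We show that this duality, in its
general form for reductive groups with connected centre, comes from an
equivalence of categories. If $q'$ is $\ell$-adically close to $-q$, then
the unipotent $\ell$-blocks of $\G(q)$ and of its Ennola dual $\G^-(q')$ are
related by a perverse derived equivalence. This holds for every non-defining
prime $\ell$ and for arbitrary defect groups. As a consequence, Brou\'e's
abelian defect group conjecture holds for $\GU_n(q)$ in every non-defining
characteristic.
\end{abstract}

\maketitle

\section{Introduction} \label{sec1}

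The results of this paper concern blocks of finite groups of Lie type; the
question behind them is older and concerns character tables. These tables
behave as if the order $q$ of the ground field were an indeterminate, so
that congruent parameters should give congruent values. Geck \cite{Ge2}
proved such a congruence for the Green functions at the parameters $q$ and
$q^r$, and thereby completed the proof by Hartley--Turull \cite{HaTu} of
degree-divisibility for the Glauberman correspondence. The best known
relation of this kind is the one between $q$ and $-q$. It was conjectured
for unitary groups by Ennola \cite{En} and proved by Kawanaka \cite{Ka}.
Brou\'e--Malle--Michel \cite{BMM} extended it to the unipotent characters of
any generic reductive group $\G$ and its Ennola dual $\G^-$. For example,
$\GL_n^-=\GU_n$, $E_6^-={^2\!E}_6$ and $E_8^-=E_8$.

One would like to know whether this relation between numbers comes from a
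relation between modules. Let $\ell$ be a prime not dividing $q$, and let
$A(\G,q)$ be the sum of the unipotent blocks of $\Z_\ell\G(q)$. For a generic
maximal torus $\T$ of $\G$, let $\Psi_\T$ be the sum of the Deligne--Lusztig
characters $R_\T(\vartheta)$, where $\vartheta$ runs over the characters of
$\T(q)$ of $\ell$-power order. Our main result is the following.

\medskip
\noindent {\bf Ennola Duality}. \textit{Assume that $\G$ has connected centre
and is not of Suzuki or Ree type. Given $\ell$ and $q$, there is $n\geq 1$
such that, for every prime power $q'\equiv -q \bmod \ell^n$, there is a
$\Z_\ell$-linear equivalence}
\[ \Theta\colon D^b\bigl(A(\G,q)\bigr)\stackrel{\sim}{\longrightarrow}
D^b\bigl(A(\G^-,q')\bigr)\]
\textit{with the following properties.}
\begin{itemize}
\item[(a)] \textit{$\Theta$ takes $\Psi_\T$ to $\pm\Psi_{\T^-}$ for every
$\T$.}
\item[(b)] \textit{Over $\overline{\F}_\ell$, the equivalence $\Theta$ is
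perverse. That is, the simple modules on both sides are divided into levels
$1,\ldots,h$, and there are integers $a_1,\ldots,a_h$ and a level-preserving
bijection $V\mapsto V^-$ such that the following holds. If $V$ has level $i$,
then $V^-$ is a composition factor of $H^*(\Theta V)$ exactly once, in degree
$-a_i$, and all other composition factors have level less than~$i$.}
\end{itemize}
\textit{The integers $a_i$ depend only on $\ell$ and the root datum.}
\medskip

Such $q'$ exist by Dirichlet's theorem. Bad primes, including $\ell=2$, are
allowed, and there is no condition on the defect groups. A perverse
equivalence determines its target from its source, the levels and the
integers $a_i$; see Chuang--Rouquier \cite{CR2}. So the unipotent blocks of
$\G^-(q')$, with their decomposition matrices, are determined by those of
$\G(q)$ and these data.

The corresponding statement for fusion systems is due to
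Broto--M{\o}ller--Oliver \cite{BMO}. A derived form of Ennola duality belongs
to the conjectural picture of Dudas and Rouquier; see \cite[\S 6]{Ro}. To our
knowledge it was available only in special cases, such as blocks with cyclic
or tame defect groups. For unitary groups, we obtain the analogue of the
theorems of Chuang--Rouquier \cite{CR1} on $\GL_n(q)$.

\medskip
\noindent {\bf Blocks of unitary groups}. \textit{Let $\ell\nmid q$, and take
coefficients in the ring of integers of a sufficiently large finite extension
of $\Q_\ell$.}
\begin{itemize}
\item[(a)] \textit{For odd $\ell$, unipotent blocks of $\GU_n(q)$ and
$\GU_m(q)$ of the same weight are derived equivalent.}
\item[(b)] \textit{Every block of $\GU_n(q)$ with abelian defect groups is
derived equivalent to its Brauer correspondent.}
\end{itemize}
\medskip

Dudas--Varagnolo--Vasserot \cite{DVV} proved (b) for unipotent blocks at
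linear primes, and (a) for blocks lying in one orbit of an affine Weyl group.

The reason for expecting $\Theta$ is easy to explain. The Frobenius map of
$\G(q)$ acts on a maximal torus as $q\phi$. That of ``$\G^-(-q)$'' would act
as $w_0q\phi$, where $w_0$ is the longest element of the Weyl group, and
twisting by a Weyl group element ought to change nothing. Two difficulties
arise. First, $w_0$ has to be lifted to the braid group, where it acts by a
complex whose degrees must be controlled. Second, there is no field with
$-q$ elements, so the congruence $q'\equiv -q$ has to be turned into an
isomorphism of algebras.

Our main tool is the description of $A(\G,q)$ as a twisted trace of a
category of Soergel bimodules, due to Eteve \cite{Et1}, \cite{Et2},
\cite{Et3}, Zhu \cite{Zhu} and Gaitsgory--Rozenblyum--Varshavsky \cite{GRV}.
The closest earlier result is also in \cite{Et3}: over $\F_\ell$, the
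unipotent blocks of $\G(q)$ and $\G(q')$ are Morita equivalent when $q'$ is
$\ell$-adically close to $q$.

Section~\ref{sec2} recalls this description. In Section~\ref{sec3} we
construct a tilting complex from the half twist. The main result of
Section~\ref{sec4} is Theorem~\ref{thmcell}: in any characteristic, the half
twist acts on each two-sided cell in a single degree. Section~\ref{sec5}
deals with congruences between parameters. The two statements above are
proved in Sections~\ref{sec6} and~\ref{sec7}.

We do not show that $\Theta$ is splendid, and the exponent $n$ is not made
explicit. For the pairs $(q,q^r)$ of \cite{Ge2}, our method gives a Morita
equivalence over $\Z_\ell$ only when $r$ lies in a suitable residue class;
see Corollary~\ref{corglau}.

\section{Unipotent blocks and Soergel bimodules} \label{sec2}

We write $\cO=\Z_\ell$ and $k=\overline{\F}_\ell$. The set-up is that of
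\cite[\S 1.1]{Et3}.

\subsection{Generic groups} \label{sub21}

A generic group $\G$ consists of a root datum $(X,Y,\Phi,\Phi^\vee)$, with
Weyl group $W$, and a coset $W\phi$, where $\phi$ is an automorphism of
finite order of the root datum. We assume that $X/\Z\Phi$ is torsion-free,
which means that the centre is connected. Fix a base of $\Phi$, with set of
simple reflections $S$, and choose $\phi$ to preserve this base. Let
$\sigma$ be the automorphism of $Y$ dual to $\phi$. Each $w\in W$ defines a
generic maximal torus $\T_w$, of type $w\phi$.

The Ennola dual $\G^-$ has the same root datum and the coset $-W\phi$. If
$\T$ has type $w\phi$, then $\T^-$ has type $-w\phi$. The element of $-W\phi$
which preserves the base is $-w_0\phi$, so that
\begin{equation} \label{eqsigma}
\sigma^-=-w_0\sigma.
\end{equation}

\subsection{Soergel bimodules} \label{sub22}

Let $R$ be the completion of the group algebra $\cO[Y]$ at its augmentation
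ideal. The group $\GL(Y\otimes\Z_\ell)$ acts on $R$. The ring $Z:=R^W$ is
complete, local and noetherian, with maximal ideal $\fm$ and residue field
$\F_\ell$, and $R$ is finite over~$Z$.

We write tensor products over $R$ by juxtaposition. For $s\in S$, put
$B_s=R\otimes_{R^s}R$. A \emph{word} of length $j$ is a bimodule
$B_{s_1}\cdots B_{s_j}$. Let $\cS$ be the full category of $R$-bimodules
which are direct summands of finite sums of words. Its objects are free as
left and as right modules, and the two actions of $Z$ on them agree. So $\cS$
is a $Z$-linear monoidal category with finitely generated Hom-spaces; in
particular, it is Krull--Schmidt. It is rigid, and its indecomposable objects
are indexed by $W$; see \cite{BR}, \cite{Et3}. Let $M$ be the direct sum of
these indecomposable objects, and let $\cK=K^b(\cS)$.

Let $\cN$ be the normaliser of $S$ in $\GL(Y\otimes \Z_\ell)$. It contains
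$\sigma$, $w_0$ and the scalars $\gamma\in\Z_\ell^\times$. The scalars and
$w_0$ are central in $\cN$. For $\theta\in\cN$, twisting both actions of $R$
by $\theta$ gives a monoidal autoequivalence $\theta_*$ of $\cS$.

\subsection{Rouquier complexes} \label{sub23}

For $s\in S$, let $\Delta_s\in\cK$ be the complex $B_s\rightarrow R$ given by
multiplication, with $B_s$ in degree~$0$. These complexes are invertible and
satisfy the braid relations in $\cK$. (They correspond to the free-monodromic
standard sheaves; see \cite{BR}, \cite{Et1}.) Thus we have objects
$\Delta_w$ for $w\in W$. The \emph{half twist} is $\Delta:=\Delta_{w_0}$.

The only cohomology of $\Delta_s$ is the twisted bimodule $R_s$, in
degree~$0$. Hence the only cohomology of $\Delta^{\pm 1}$ is $R_{w_0}$, in
degree~$0$. Since $B_sB_s\cong B_s\oplus B_s$, we have $[\Delta_s]^2=1$ in
$K_0(\cK)$, and so $[\Delta_v][\Delta_w]=[\Delta_{vw}]$ for all $v,w\in W$.

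\subsection{The algebras $E(\theta)$} \label{sub24}

Let $\theta\in\cN$ and $a,b\in\cK$. Define $H_\theta(a,b)$ to be the quotient
of $\bigoplus_{x\in\cS}\Hom_\cK(xa,b\,\theta_*x)$ by the relations
\[ [x,\,f\circ(u\otimes 1_a)]=[x',\,(1_b\otimes\theta_*u)\circ f]
\qquad (u\colon x\rightarrow x',\;\; f\colon x'a\rightarrow b\,\theta_*x).\]
These are the morphism spaces of a category, with composition
\[ [y,g]\circ[x,f]=[yx,\,(g\otimes 1_{\theta_*x})\circ(1_y\otimes f)].\]
We put $E(\theta):=H_\theta(M,M)$. The relations form a $Z$-submodule and the
composition is $Z$-bilinear, so $E(\theta)$ is a $Z$-algebra. It is finitely
generated as a $Z$-module, because the summand with $x=M$ already maps onto
it. For an indecomposable summand $b$ of $M$, the projection onto $b$ defines
an idempotent $\varepsilon_b\in E(\theta)$, with $x=R$.

\subsection{The trace of Frobenius} \label{sub25}

We need the following known result.

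\begin{thm}[\cite{BR}, \cite{Et1}, \cite{Et2}, \cite{Et3}, \cite{GRV},
\cite{Zhu}] \label{thmtrace}
Let $q$ be a prime power prime to $\ell$, $A=A(\G,q)$ and $\theta=q\sigma$.
There is an exact functor $\tr\colon\cK\rightarrow D^b(A)$ with the following
properties.
\begin{itemize}
\item[(a)] $\tr M$ is a finitely generated projective generator for $A$.
\item[(b)] Let $a,b\in\cK$ be such that $\Hom_\cK(xa,bx'[j])=0$ for all
$x,x'\in\cS$ and $j\neq 0$. Then $\Hom(\tr a,\tr b[j])=0$ for $j>0$, and
$\Hom(\tr a,\tr b)=H_\theta(a,b)$, compatibly with composition.
\item[(c)] The character of $\tr\Delta_w$ is $\pm\Psi_{\T_w}$.
\end{itemize}
\end{thm}

Let us indicate how this is contained in the references. The derived category
of $A$ is the categorical trace of $\theta_*$ on the Ind-completion of the
category of complexes over $\cS$; see \cite[\S 1.1]{Et3}. We take $\tr$ to be
the canonical functor. It sends standard objects to Deligne--Lusztig
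complexes, which gives (c), and tilting objects to projective modules
\cite{Et2}, \cite{Zhu}, which gives (a). As in the trace of any rigid
monoidal category (cf.\ \cite{GHW}), $\RHom(\tr a,\tr b)$ is the Hochschild
complex of $\cS$ with coefficients in the bimodule
$(x,x')\mapsto\RHom(xa,b\,\theta_*x')$. Under the hypothesis of (b), this
bimodule lies in degree~$0$. So the Hochschild complex lies in degrees
$\leq 0$, and its $H^0$ is $H_\theta(a,b)$. (With the opposite convention for
twisted traces, replace each element of $\cN$ by its inverse; this does not
affect the arguments below.)

\medskip
\textit{Thus $A(\G,q)$ is Morita equivalent to $E(q\sigma)^{\rm op}$, and our
task is to compare the algebras $E(q\sigma)$ and $E(q'\sigma^-)$.}

\section{Conjugating by the half twist} \label{sec3}

We first show that $\Delta$ is central up to the twist by $w_0$. For the
usual graded Soergel bimodules, this is due to Elias--Hogancamp \cite{EH2}.
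We only need it in the homotopy category, where the proof is short.

\begin{lem} \label{lem31} For $x\in\cS$, the complex $\Delta x\Delta^{-1}$ is
isomorphic in $\cK$ to an object of $\cS$.
\end{lem}

\begin{proof} The functor $c(x)=\Delta x\Delta^{-1}$ is a monoidal
autoequivalence of $\cK$. So it is enough to treat $x=B_s$. Put $t=w_0sw_0$.
The braid relations give $c(\Delta_s)\cong\Delta_t$.

Let $\delta_s\colon R\rightarrow\Delta_s[1]$ be the chain map given by the
identity of $R$. Its cone is $B_s[1]$. Every chain map
$R\rightarrow\Delta_s[1]$ has the form $\delta_s\circ r$ with
$r\in\End(R)=R$. Thus $\delta_s$ generates the $R$-module
$\Hom_\cK(R,\Delta_s[1])$, and so $c(\delta_s)$ generates
$\Hom_\cK(R,\Delta_t[1])$. Since $R$ is local, $c(\delta_s)$ and $\delta_t$
differ by a unit of $R$. Hence they have isomorphic cones, that is,
$c(B_s)\cong B_t$.
\end{proof}

\begin{prop} \label{prop32} There are isomorphisms
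$\beta_x\colon\Delta x\rightarrow (w_{0*}x)\Delta$ in $\cK$, natural in
$x\in\cS$, such that $\beta_R=1$ and
$\beta_{xy}=(1\otimes\beta_y)\circ(\beta_x\otimes 1)$.
\end{prop}

\begin{proof} Let $x,y\in\cS$. On complexes which are isomorphic to objects
of $\cS$, the functor $H^0$ to $R$-bimodules is fully faithful. We apply this
to $\Delta x\Delta^{-1}$ and $y$. By \S\ref{sub23} and the K\"unneth formula,
we find that $H^0$ gives a bijection
\[ \Hom_\cK(\Delta x,y\Delta)\stackrel{\sim}{\longrightarrow}
\Hom_{R\text{-}R}(R_{w_0}x,\,yR_{w_0}),\]
under which isomorphisms correspond to isomorphisms. Let $\beta_x$ be the
preimage of the canonical isomorphism $R_{w_0}x\cong(w_{0*}x)R_{w_0}$. The
required properties are equalities in spaces of the form
$\Hom_\cK(\Delta x,y\Delta)$. So they can be checked after applying $H^0$,
and then they are clear.
\end{proof}

\begin{thm} \label{thmtilt} Let $A=A(\G,q)$ and $\theta=q\sigma$. Then
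$T:=\tr(M\Delta)$ is a tilting complex for $A$. There is an isomorphism
$E(w_0\theta)\cong\End(T)$ which takes $\varepsilon_b$ to the projection onto
$\tr(b\Delta)$. This algebra is an $\cO$-order in a semisimple
$\Q_\ell$-algebra.
\end{thm}

\begin{proof} By Theorem~\ref{thmtrace}(a), $T$ is perfect. As $\Delta$ is
invertible, $M\Delta$ generates $\cK$ as a thick subcategory. So the thick
subcategory generated by $T$ contains $\tr M$, and hence all perfect
complexes.

Let $x,x'\in\cS$. Using $\beta_{x'}$ and cancelling $\Delta$, we obtain
\[ \Hom_\cK(xM\Delta,\,M\Delta x'[j])\cong
\Hom_\cK(xM,\,M(w_{0*}x')[j]).\]
This is zero for $j\neq 0$, so Theorem~\ref{thmtrace}(b) applies to
$a=b=M\Delta$. Taking $x'=\theta_*x$ and $j=0$, we see that
\[ [x,f]\mapsto
[x,\,(1_M\otimes\beta_{\theta_*x}^{-1})\circ(f\otimes 1_\Delta)]\]
is a bijection $E(w_0\theta)\rightarrow H_\theta(M\Delta,M\Delta)=\End(T)$.
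Indeed, it matches the relations on the two sides because $\beta$ is natural.
It respects composition by the formula for $\beta_{xy}$, and it has the
stated effect on $\varepsilon_b$ because $\beta_R=1$.

Now $C=\RHom_A(T,T)$ is a perfect complex of $\cO$-modules, and $H^j(C)=0$
for $j>0$ by Theorem~\ref{thmtrace}(b). Since $A$ is a symmetric algebra, $C$
is isomorphic to its $\cO$-dual. The free part of $H^j(C)$ contributes to the
dual in degree $-j$, and the torsion part contributes in degree $1-j$. It
follows that $H^j(C)=0$ for $j<0$ and that $H^0(C)$ is free. Thus $T$ is a
tilting complex and $\End(T)$ is an order. Finally, $\Q_\ell\otimes\End(T)$
is the endomorphism algebra of a bounded complex over the semisimple algebra
$\Q_\ell\otimes A$, so it is semisimple.
\end{proof}

\section{Evaluating the half twist on cells} \label{sec4}

Two indecomposable objects $u,v$ of $\cS$ lie in the same \emph{cell} if $v$
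is a summand of $MuM$ and $u$ is a summand of $MvM$. These are the two-sided
cells of the $\ell$-canonical basis. We number them $c_1,\ldots,c_h$ in such
a way that, for each $i$, the additive category $\cS_{\geq i}$ generated by
$c_i,\ldots,c_h$ is stable under tensoring with $\cS$ on both sides. Put
$\cS_{>i}=\cS_{\geq i+1}$.

A bounded complex over a Krull--Schmidt category is \emph{minimal} if its
differentials lie in the radical. Every bounded complex is the direct sum of
a minimal complex and a contractible one. The minimal summand is determined,
up to isomorphism, by the homotopy type.

For Kazhdan--Lusztig cells in the Hecke algebra, the analogue of the next
result is due to Mathas \cite{Ma} and Lusztig \cite{Lu}. Categorical versions
in characteristic~$0$ are found in \cite{BFO} and \cite{EH1}. Our proof works
in any characteristic. Its use of Perron--Frobenius theory is inspired by
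\cite{KMMZ}.

\begin{thm} \label{thmcell} For each $i$ there is $a_i\in\Z$ with the
following property. Let $b\in c_i$ and $\eta=\pm 1$. Then all terms of the
minimal complex of $b\Delta^\eta$ lie in $\cS_{\geq i}$, and those in degrees
other than $\eta a_i$ lie in $\cS_{>i}$.
\end{thm}

\begin{proof} The first assertion is clear. Let $\cC$ be the quotient of
$\cS_{\geq i}$ by the morphisms which factor through $\cS_{>i}$. This is a
Krull--Schmidt category whose indecomposable objects are the elements of
$c_i$, and minimal complexes remain minimal in $\cC$. So we must show that
the objects $b\Delta^{\eta}$ of $K^b(\cC)$ are concentrated in degree
$\eta a_i$.

The category $\cK$ acts on $K^b(\cC)$ on both sides. In particular,
$C\mapsto C\Delta$ is an autoequivalence. Put $\Pi(C)=MCM$. By
Proposition~\ref{prop32}, we have $\Delta M\cong M\Delta$, and hence
\begin{equation} \label{eqcomm}
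\Pi(C\Delta)\cong\Pi(C)\Delta \qquad\mbox{in $K^b(\cC)$}.
\end{equation}
For all $u,v\in c_i$, the object $v$ is a summand of $\Pi(u)$. By the
Perron--Frobenius theorem, there are a real number $\lambda>0$ and an additive
function $d$ on the objects of $\cC$, positive on non-zero objects, such that
$d(\Pi(u))=\lambda d(u)$ for all $u\in\cC$.

For a bounded complex $C$ over $\cC$, let $\mu(C)$ be the sum of the values
of $d$ on the terms of its minimal complex. Then $\mu(C)\leq\sum_jd(C^j)$,
with equality if and only if $C$ is minimal. Choose $b\in c_i$ for which
$\rho:=\mu(b\Delta)/d(b)$ is smallest. By additivity, we have
$\mu(u\Delta)\geq\rho\, d(u)$ for all $u\in\cC$. Let $C_0$ be the minimal
complex of $b\Delta$, and put $C=\Pi(C_0)$. By \eqref{eqcomm},
\[ \mu(C)=\mu(\Pi(b)\Delta)\geq\rho\, d(\Pi(b))=\lambda\mu(C_0)
=\sum_j d(C^j).\]
Therefore $C$ is minimal. It is non-zero, since $C_0$ is non-zero.

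Let $r\leq s$ be the lowest and the highest degree in which $C$ is non-zero.
Both $C^r=\Pi(C_0^r)$ and $C^s=\Pi(C_0^s)$ have $b$ as a summand. The
composite $C^r\rightarrow b\rightarrow C^s$ of a projection and an inclusion
defines a chain map $C\rightarrow C[s-r]$. This composite is not in the
radical, whereas the differentials of $C$ are. So the chain map is not
homotopic to zero. On the other hand, $C\cong\Pi(b)\Delta$, and so
\[ \Hom_{K^b(\cC)}(C,C[s-r])\cong\Hom_{K^b(\cC)}(\Pi(b),\Pi(b)[s-r]).\]
The right hand side vanishes unless $r=s$. Hence $C$ is concentrated in one
degree, which we call $a_i$. Every $u\in c_i$ is a summand of $\Pi(b)$, so
$u\Delta$ is also concentrated in degree $a_i$.

The same argument applies to $\Delta^{-1}$ and gives a degree $a_i'$. Since
$b\Delta^{-1}\Delta\cong b$, we have $a_i'=-a_i$.
\end{proof}

\begin{exmp} Let $\G=\PGL_2$, so that $\G^-=\G$. The cells are $c_1=\{R\}$
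and $c_2=\{B_s\}$. We have $a_1=1$ and, since $B_s\Delta_s\cong B_s$, also
$a_2=0$. Let $\ell\geq 5$ divide $q-1$, so that $\ell$ divides $q'+1$. Both
unipotent blocks have a Brauer tree with two edges. The exceptional vertex is
in the middle for $q$ and at an end for $q'$. So the derived equivalence in
Ennola Duality cannot be replaced by a Morita equivalence.
\end{exmp}

\section{Varying the parameter} \label{sec5}

We now show that $E(\theta)$ is locally constant under multiplication of
$\theta$ by scalars. The idea of varying $q$ continuously in $\Z_\ell^\times$
is from \cite{Et3}. We need a version over $\cO$ which also applies at
$w_0q\sigma$, so we give a complete argument.

\begin{lem} \label{lem51} For each $N\geq 1$, there is $n\geq 1$ with the
following property. If $\theta\in\cN$ and $\gamma\equiv 1\bmod\ell^n$, then
there is an isomorphism of $Z$-algebras
\[ E(\theta)/\fm^NE(\theta)\cong E(\gamma\theta)/\fm^NE(\gamma\theta)\]
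which takes each $\varepsilon_b$ to $\varepsilon_b$.
\end{lem}

\begin{proof} Let $\cS/\fm^N$ be the category obtained by reducing the
Hom-spaces of $\cS$ modulo $\fm^N$. The algebra $E(\theta)/\fm^NE(\theta)$
results from applying the construction of \S\ref{sub24} to $\cS/\fm^N$. So it
suffices to show that, for $\gamma$ close to $1$, the monoidal functor
$\gamma_*$ is isomorphic to the identity on $\cS/\fm^N$.

As $\gamma$ commutes with $W$, it acts diagonally on each word $x$. This
identifies $\gamma_*x$ with $x$, compatibly with tensor products. Then
$\gamma_*$ acts on morphisms between words by conjugation with $\gamma$. Call
a morphism $f\colon x\rightarrow y$ between words \emph{good} if it is fixed
modulo $\fm^N\Hom(x,y)$. Sums, composites and tensor products of good
morphisms are good. We must show that all morphisms between words are good;
the resulting isomorphism of functors then extends to direct sums and
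summands.

First fix $x,y$ and let $H=\Hom(x,y)$. The submodules
\[ H_j=\{f\in H\mid f(x)\subseteq\fm^jy\}\]
are closed in the compact module $H$, and their intersection is zero. So
$H_j\subseteq\fm^NH$ for some $j$. The elements of $Y$ have $\ell$-power
order in the finite local ring $R/\fm^jR$. Hence, if $\gamma$ is close
to~$1$, it acts trivially on this ring, and so also on $x/\fm^jx$ and
$y/\fm^jy$. Then every $f\in H$ is good.

Now choose $L$ such that each indecomposable object of $\cS$ is a summand of
a word of length $\leq L$. Choose $n$ such that all morphisms between words
of length $\leq L+1$ are good. We claim that the identity of any word $x$ is
a sum of composites $x\rightarrow y\rightarrow x$ of good morphisms, where
the words $y$ have length $\leq L$. This is clear for the empty word. If it
holds for $x$, then tensoring with $B_s$ reduces the claim for $xB_s$ to the
claim for the words $yB_s$. For these it holds by the choice of $L$ and $n$.
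Finally, compose an arbitrary morphism between words with such decompositions
of the identity on both sides. This expresses it as a sum of composites of
good morphisms.
\end{proof}

\begin{lem}[Cf.\ D.~G.~Higman \cite{Hi}] \label{lem52} Let $E$ be an
$\cO$-order in a semisimple $\Q_\ell$-algebra. There is $m\geq 1$ with the
following property. If $E'$ is an $\cO$-order, then any isomorphism
$E/\ell^mE\rightarrow E'/\ell^mE'$ agrees modulo $\ell$ with an isomorphism
$E\rightarrow E'$.
\end{lem}

\begin{proof} Choose $t\geq 0$ such that $\ell^t$ times a separability
idempotent of $\Q_\ell\otimes E$ lies in $E\otimes E^{\rm op}$. Then $\ell^t$
annihilates the Hochschild cohomology of $E$ in positive degrees, with any
coefficients. We take $m=2t+1$.

Let $f\colon E\rightarrow E'$ be an $\cO$-linear bijection which is
multiplicative modulo $\ell^j$, where $j\geq m$. Write
$f(uv)-f(u)f(v)=\ell^jc(u,v)$. Then $c$ is a $2$-cocycle with values in the
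$E$-bimodule $E'/\ell^jE'$. So there is a linear map
$g\colon E\rightarrow E'$ such that
\[ \ell^tc(u,v)\equiv f(u)g(v)-g(uv)+g(u)f(v) \bmod \ell^j.\]
The bijection $f+\ell^{j-t}g$ is multiplicative modulo $\ell^{2j-2t}$, and
$2j-2t>j$. We start with a linear lift of the given isomorphism, repeat this
step, and pass to the limit.
\end{proof}

\begin{prop} \label{prop53} Let $\theta\in\cN$ be such that $E(\theta)$ is an
$\cO$-order in a semisimple algebra. There is $n\geq 1$ with the following
property. If $\gamma\equiv 1\bmod\ell^n$ and $E(\gamma\theta)$ is an
$\cO$-order, then there is an isomorphism $E(\theta)\cong E(\gamma\theta)$
which takes each $\varepsilon_b$ to a conjugate of $\varepsilon_b$.
\end{prop}

\begin{proof} Take $m$ as in Lemma~\ref{lem52}, and let $\bar E$, $\bar E'$
be the reductions of $E(\theta)$, $E(\gamma\theta)$ modulo $\ell^m$. As
$\bar E$ is finite, we have $\fm^{N-1}\bar E=0$ for some $N$. Take $n$ as in
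Lemma~\ref{lem51}. Then $\bar E'/\fm^N\bar E'\cong\bar E$ as $Z$-algebras,
and so $\fm^{N-1}\bar E'=\fm^N\bar E'$. By Nakayama's Lemma, this module is
zero. Thus $\bar E\cong\bar E'$, by an isomorphism which matches the
idempotents $\varepsilon_b$. Now apply Lemma~\ref{lem52}, and note that
idempotents which are congruent modulo $\ell$ are conjugate.
\end{proof}

\begin{cor} \label{corglau} If $q'$ is a prime power which is sufficiently
close to $q$ in $\Z_\ell$, then $A(\G,q)$ and $A(\G,q')$ are Morita
equivalent. In particular, this holds for $q'=q^r$ whenever $r\equiv 1$
modulo a suitable integer.
\end{cor}

\begin{proof} By Theorem~\ref{thmtrace}, we can apply
Proposition~\ref{prop53} with $\theta=q\sigma$ and $\gamma=q'/q$. If
$r\equiv 1\bmod(\ell-1)\ell^n$, then $q^r\equiv q\bmod\ell^n$.
\end{proof}

\section{Proof of Ennola Duality} \label{sec6}

Put $A=A(\G,q)$ and $\theta=q\sigma$. By Theorem~\ref{thmtilt}, we can apply
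Proposition~\ref{prop53} to $w_0\theta$. Let $n$ be the resulting integer,
and let $q'\equiv -q\bmod\ell^n$ be a prime power. Put $A'=A(\G^-,q')$, and
let $\tr'\colon\cK\rightarrow D^b(A')$ be the functor of
Theorem~\ref{thmtrace}.

\begin{lem} \label{lem61} There is an equivalence
$\Theta\colon D^b(A)\rightarrow D^b(A')$, given by a two-sided tilting
complex, such that $\Theta(\tr(x\Delta))\cong\tr' x$ for all $x\in\cS$.
\end{lem}

\begin{proof} By \eqref{eqsigma}, we have $q'\sigma^-=\gamma w_0\theta$,
where $\gamma=-q'/q\equiv 1\bmod\ell^n$. The algebra
$E(q'\sigma^-)=\End(\tr'M)$ is an $\cO$-order. So Theorem~\ref{thmtilt} and
Proposition~\ref{prop53} give
\[ \End(\tr(M\Delta))\cong E(w_0\theta)\cong E(q'\sigma^-)=\End(\tr'M).\]
Here $\tr(M\Delta)$ is a tilting complex for $A$, and $\tr'M$ is a projective
generator for $A'$. Rickard's theorem \cite{Ri} yields an equivalence which
takes the former to the latter and induces this isomorphism. The isomorphism
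matches the idempotents $\varepsilon_b$ up to conjugacy. This gives the last
assertion for indecomposable $x$, and hence for all $x\in\cS$.
\end{proof}

The classes of the objects of $\cS$ generate $K_0(\cK)$. So $\Theta$ takes
the class of $\tr(x\Delta)$ to that of $\tr'x$, for every $x\in\cK$. Take
$x=\Delta_w$. By \S\ref{sub23} and Theorem~\ref{thmtrace}(c), the first class
is $\pm\Psi_{\T}$, where $\T$ has type $ww_0\phi$. The second is
$\pm\Psi_{\T'}$, where $\T'$ has type $w(-w_0\phi)$. Thus $\T'=\T^-$, which
proves (a).

For (b), we extend scalars to $k$ and keep the notation. Define the
\emph{level} of an indecomposable projective $A$-module, and of its simple
quotient, to be the largest $i$ such that it is a summand of $\tr b$ for some
$b\in c_i$. This exists by Theorem~\ref{thmtrace}(a). Levels for $A'$ are
defined in the same way, using $\tr'$. Say that a bounded complex of
projective modules has \emph{type} $(i,a)$ if all indecomposable summands of
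its terms have level $\geq i$, and those of level $i$ occur only in
degree~$a$.

\begin{lem} \label{lem62} Let $P$ and $P'$ be indecomposable projective
modules of level $i$, for $A$ and $A'$ respectively. Then the minimal complex
of $\Theta^{-1}P'$ has type $(i,a_i)$, and that of $\Theta P$ has type
$(i,-a_i)$.
\end{lem}

\begin{proof} Consider an exact functor from $\cK$ to $D^b(A)$ or $D^b(A')$
which sends $\cS$ to projective modules. By induction on the length, using
cones, it sends a complex with terms $x^j$ to a complex whose terms are the
images of the $x^j$. We apply this to $\tr$ and to
$x\mapsto\Theta(\tr(x\Delta))$. On objects of $\cS$, the latter functor
agrees with $\tr'$ up to isomorphism, by Lemma~\ref{lem61}.

Let $b\in c_i$. By Theorem~\ref{thmcell}, the object
$\Theta^{-1}(\tr'b)\cong\tr(b\Delta)$ is represented by a complex of type
$(i,a_i)$. Similarly, $\Theta(\tr b)\cong\Theta(\tr((b\Delta^{-1})\Delta))$
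is represented by a complex of type $(i,-a_i)$. These properties pass to the
minimal complexes of direct summands.
\end{proof}

Let $L_i$ be the free abelian group on the indecomposable projective
$A$-modules of level $\geq i$, and define $L_i'$ similarly for $A'$. By
Lemma~\ref{lem62}, $\Theta$ induces isomorphisms $L_i\cong L_i'$. Moreover,
$(-1)^{a_i}\Theta$ induces an isomorphism
$L_i/L_{i+1}\cong L_i'/L_{i+1}'$ whose matrix and inverse matrix both have
non-negative integer entries. So this is a permutation matrix. It defines a
level-preserving bijection $V\mapsto V^-$ between the simple modules.

Write $P_V$ for the projective cover of $V$. If $U$ has level $i$, then
Lemma~\ref{lem62} now shows that the minimal complex $T_U$ of
$\Theta^{-1}P_{U^-}$ contains $P_U$ exactly once, in degree $a_i$. All other
indecomposable summands of its terms have level $>i$. For simple $A$-modules
$U,V$, we have
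\[ [H^j(\Theta V):U^-]=\dim\Hom(P_{U^-},\Theta V[j])=\dim\Hom(T_U,V[j]).\]
As $T_U$ is minimal, this is the multiplicity of $P_V$ in $T_U^{-j}$. Let $V$
have level $i$. Then this multiplicity is $1$ if $U=V$ and $j=-a_i$. In all
other cases it is zero, unless $U$ has level $<i$. This proves (b). The
integers $a_i$ were defined in terms of $\cS$ alone, so the proof of Ennola
Duality is complete. \qed

\section{Blocks of unitary groups} \label{sec7}

We now replace $\cO$ by the ring of integers of a sufficiently large finite
extension of $\Q_\ell$. As usual, $\GL_n(-q)$ stands for $\GU_n(q)$.

Let $\ell$ be odd and $\epsilon=\pm 1$. Let $e$ be the order of $\epsilon q$
modulo $\ell$, and let $\ell^a$ be the $\ell$-part of $(\epsilon q)^e-1$. We
recall the following facts from Fong--Srinivasan \cite{FS} and Geck
\cite{Ge1}. The unipotent blocks of $\GL_n(\epsilon q)$ are labelled by the
$e$-cores $\kappa$ with $n=|\kappa|+ew$ for some $w\geq 0$; the integer $w$
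is the \emph{weight}. The number of simple modules in a block of weight $w$
is the number of $e$-tuples of partitions of total size $w$. A defect group
$D$ is abelian if and only if $w<\ell$. In that case
\[ N_{\GL_n(\epsilon q)}(D)\cong\GL_{n-ew}(\epsilon q)\times
\bigl((C.e)\wr\fS_w\bigr),\]
where $C$ is cyclic of order $|(\epsilon q)^e-1|$. The Brauer correspondent
is the product of a block of defect zero of the first factor and the
principal block of the second. So it is Morita equivalent to
\begin{equation} \label{eqlocal}
\cO\bigl[(C_{\ell^a}\rtimes C_e)\wr\fS_w\bigr],
\end{equation}
where the cyclic group $C_e$ acts faithfully on $C_{\ell^a}$.

\begin{lem} \label{lem71} Let $\ell$ be odd, and let $q'$ be a prime power
which is sufficiently close to $-q$ in $\Z_\ell$. Then $q'$ and $-q$ have the
same invariants $e$ and $a$, and each unipotent block of $\GU_n(q)$ is
derived equivalent to a unipotent block of $\GL_n(q')$ of the same weight.
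\end{lem}

\begin{proof} The first assertion is clear. Apply Ennola Duality with
$\G=\GU_n$ and $\G^-=\GL_n$. A derived equivalence matches the blocks on the
two sides and preserves their numbers of simple modules. If $e\geq 2$, this
number is a strictly increasing function of the weight. If $e=1$, each side
has one unipotent block, of weight~$n$.
\end{proof}

We can now prove the statement on unitary groups in Section~\ref{sec1}. For
(a), choose $q'$ such that Lemma~\ref{lem71} applies to both $\GU_n(q)$ and
$\GU_m(q)$. If $e=1$, then $n=m$ and there is nothing to prove. Otherwise,
unipotent blocks of $\GL_n(q')$ and $\GL_m(q')$ of the same weight are
derived equivalent by \cite[\S 7.3]{CR1}. This proves (a).

For (b), consider first a unipotent block. If $\ell=2$, this is the principal
block. Its defect groups are abelian only for $n=1$, where the assertion is
trivial. Let $\ell$ be odd. By Lemma~\ref{lem71}, our block is derived
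equivalent to a unipotent block of $\GL_n(q')$ of the same weight $w<\ell$.
Brou\'e's conjecture holds for general linear groups in non-defining
characteristic; see \cite[\S 7.3]{CR1}, and \cite{Pu} for $e=1$. Hence our
block is derived equivalent to the algebra \eqref{eqlocal}, and so to its own
Brauer correspondent.

Finally, let $B$ be any block of $\GU_n(q)$ with abelian defect groups.
Centralisers of semisimple elements in the dual group are Levi subgroups. So,
by Bonnaf\'e--Dat--Rouquier \cite[Theorem~1.1]{BDR}, $B$ is splendidly
Rickard equivalent to a block $B_1$ of a Levi subgroup, where $B_1$ is a
unipotent block twisted by a linear character of $\ell'$-order. This Levi
subgroup is a direct product of general linear and unitary groups over
extensions of $\F_q$. A splendid equivalence preserves defect groups, fusion
systems and K\"ulshammer--Puig classes \cite{BP}. Hence the defect groups of
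$B_1$ are abelian, and the Brauer correspondents of $B$ and $B_1$ are Morita
equivalent by \cite{Ku}. By the unipotent case, applied to each factor, $B_1$
is derived equivalent to its Brauer correspondent. So the same holds for $B$,
and (b) is proved. \qed

\end{document}
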